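\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bW}{\mathbb{W}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
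\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\SUd}{\SU(d,1)}

\title{Fractional weights on $\SUd$:\\ lattices with cusps and congruence subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma\subset\SUd$ be an arithmetic lattice defined by a Hermitian form over a CM field, for instance any arithmetic lattice with cusps.
We show, for all $d\ge2$ and all $n$, that a subgroup of finite index in $\Gamma$ lifts to the connected $n$-fold cover of $\SUd$, and so carries a multiplier system of weight $\frac1n$.
This was known when $\Gamma$ is cocompact or $d=2$.
We also prove that on congruence subgroups the denominator of the weight is bounded independently of the level; in the presence of cusps it divides $24$.
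Finally, we establish the lifting property for a non-arithmetic lattice in $\SU(2,1)$.
\end{abstract}

\tableofcontents
\newpage

\section{Introduction}

\subsection{Some history}

The group $G=\SUd$ has infinite cyclic fundamental group. Besides its universal cover $\tilde G$, it therefore has one connected cover of each finite degree $n$:
\[
1\to\Z/n\to\tilde G^{(n)}\to G\to1 .
\]
To lift a lattice to $\tilde G^{(n)}$ is to extract an $n$-th root of its standard automorphy factor, which is what one needs in order to speak of modular forms with weights in $\frac1n\Z$. We study the following problem, whose first half is the main question of Hill's paper \cite{Hill1}.

\begin{quote}
\textbf{Question.} Let $\Gamma\subset G$ be a lattice and let $n\ge1$. Does some subgroup of finite index in $\Gamma$ lift to $\tilde G^{(n)}$? If $\Gamma$ is arithmetic, can a congruence subgroup do so?
\end{quote}

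For $d=1$ the first half was answered positively by Petersson \cite{Petersson}. In higher rank the picture is the opposite: Deligne \cite{Deligne} deduced from the congruence subgroup property that, for $s\ge2$, no subgroup of finite index in $\Sp_{2s}(\Z)$ lifts to a connected cover of degree greater than $2$. Throughout this paper $d\ge2$.

\paragraph{Cocompact lattices.}
The first examples, all arithmetic and with $d=2$, were found by Stover and Toledo \cite{ST1}. Hill \cite{Hill1} and, independently, Stover and Toledo \cite{ST2} then obtained lifts for all $n$ and all cocompact arithmetic lattices of the first kind (this term is explained below). Both proofs show that the K\"ahler class becomes a sum of cup products of classes of degree one on a finite cover.

\paragraph{Lattices with cusps.}
Hill \cite{Hill1} expected his theorem to remain true for lattices with cusps, and the same expectation appears in Stover's survey \cite{Stover}. The Picard modular group over $\Q(\sqrt{-3})$ is treated in \cite{ST1} and \cite{Hill1}. In \cite{Hill2}, Hill showed that it is enough to find a commensurable lattice whose first \emph{inner} cohomology is non-zero. He has recently verified this hypothesis for $d=2$, using Rogawski's endoscopic classification \cite{Hill3}. As far as we know, the general case has remained open in every dimension $d\ge3$.

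\paragraph{Congruence subgroups.}
There are congruence subgroups with multiplier systems of weight $\frac12$, and Freitag and Hill \cite{FH} found examples of weight $\frac13$ over $\Q(\sqrt{-3})$. On the basis of some computations, Hill suggested that a congruence subgroup can lift to $\tilde G^{(n)}$ only if the underlying CM field contains the $n$-th roots of unity \cite[\S1.2, Remark 5]{Hill1}. For a fixed arithmetic lattice in $\SU(2,1)$ the denominators of the weights are bounded (see \cite{FH} and the end of \cite{Hill3}), but we know of no earlier bound which is uniform in the level.

\paragraph{Non-arithmetic lattices.}
For the non-arithmetic lattices of Deligne and Mostow the problem is raised in \cite{Stover}. We are not aware of any non-arithmetic lattice with $d\ge2$ for which it has been decided.

\subsection{Statement of results}

Let $E$ be a CM field with maximal totally real subfield $F$. Let $V$ be a Hermitian space of dimension $d+1$ over $E$, of signature $(d,1)$ at one real place of $F$ and definite at the others. We write $\SU(V)$ for the group of $E$-linear isometries of $V$ of determinant $1$. The indefinite place embeds $\SU(V)$ as a dense subgroup of $G$. A lattice in $G$ is \emph{arithmetic of the first kind} if, for some such $V$ and embedding, it is commensurable with the stabilizer in $\SU(V)$ of an $\cO_E$-lattice. By the classification of forms of type $A$, every non-cocompact arithmetic lattice in $G$ arises in this way, with $F=\Q$.

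\begin{theorem}\label{thm:main}
Let $\Gamma\subset\SUd$ be an arithmetic lattice of the first kind, cocompact or not. For every $n\ge1$, some subgroup $\Gamma_n$ of finite index in $\Gamma$ lifts to $\tilde G^{(n)}$. One can arrange that $[\Gamma:\Gamma_n]\le Cn^r$, where $C$ and $r$ depend only on $\Gamma$.
\end{theorem}

In particular, the first half of the question has a positive answer for every arithmetic lattice with cusps, in every dimension. In classical language the theorem reads as follows.

\begin{theorem}\label{thm:mult}
The group $\Gamma_n$ of Theorem \ref{thm:main} has a multiplier system of weight $\frac1n$ with trivial character.
\end{theorem}

The proof also has a group-theoretical consequence.

\begin{theorem}\label{thm:linear}
Let $\Gamma$ be as in Theorem \ref{thm:main}. Its preimage in any connected cover of $\SUd$, including the universal cover, embeds in $\GL_M(\Z)$ for some $M$. In particular this preimage is residually finite.
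\end{theorem}

Our next result concerns the second half of the question. Let $w_2(F)$ be the largest integer $w$ for which $\Gal(F(\mu_w)/F)$ is killed by $2$. The integers with this property are exactly the divisors of $w_2(F)$, and $w_2(\Q)=24$.

\begin{theorem}\label{thm:cong}
Suppose that a congruence subgroup of $\SU(V)$ has a multiplier system of weight $\frac an$, with arbitrary character, where $a$ and $n$ are coprime. Then $n$ divides $w_2(F)$. If the subgroup has cusps, then $n$ divides $24$.
\end{theorem}

Hence, for $n\nmid w_2(F)$, no group $\Gamma_n$ as in Theorem \ref{thm:main} contains a congruence subgroup, however it is constructed. Lastly, the lifting property is not confined to arithmetic groups.

\begin{theorem}\label{thm:nonarith}
Let $\Gamma\subset\SU(2,1)$ be the preimage of the non-arithmetic Deligne--Mostow lattice with weights $\frac1{12}(4,4,4,5,7)$. For every $n\ge1$ there is a subgroup of index $O(n^4)$ in $\Gamma$ which lifts to $\tilde G^{(n)}$. The preimage of $\Gamma$ in any connected cover of $\SU(2,1)$ is linear and residually finite.
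\end{theorem}

Write $\sigma$ for the class in $H^2(\Gamma,\Z)$ of the preimage of $\Gamma$ in $\tilde G$. Theorems \ref{thm:main}--\ref{thm:linear} rest on the following lemma, whose cocompact case is in \cite{Hill1} and \cite{ST2}.

\begin{lemma}\label{key}
Let $\Gamma$ be an arithmetic lattice of the first kind. There are a torsion-free subgroup $\Gamma'\subset\Gamma$ of finite index and classes $\phi_i,\psi_i\in H^1(\Gamma',\Q)$ such that
\begin{equation}\label{eq:cup}
\sigma=\sum_{i=1}^r\phi_i\cup\psi_i\qquad\text{in }H^2(\Gamma',\Q).
\end{equation}
\end{lemma}

Section \ref{sec:background} fixes notation. In Section \ref{sec:example} we verify \eqref{eq:cup} by hand for the lattice of Theorem \ref{thm:nonarith}. Section \ref{sec:main} derives the lifting theorems from \eqref{eq:cup}, and Lemma \ref{key} is proved in Section \ref{sec:key}. The proof of Theorem \ref{thm:cong} occupies Section \ref{sec:cong} and depends only on Section \ref{sec:background}.

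\paragraph{Remarks}
\begin{enumerate}
\item
The plan of finding $\sigma$ in the span of the Hecke translates of a single cup product is Hill's \cite{Hill1}; a related use of Hecke translates occurs in Venkataramana's work \cite{Venky}. Hill's argument relies on the hard Lefschetz theorem and on the semisimplicity of cohomology as a Hecke module, both of which come from compactness. We work instead with differential forms, and use a convexity argument which requires only one non-zero square-integrable holomorphic $1$-form. This form need not be cuspidal, and its class need not be inner.

\item
Theorem \ref{thm:cong} is proved by reduction modulo inert primes $p$. At every congruence level, almost all such reductions contain a complete curve on which the bundle of weight one forms has degree $p^2-1$, up to a power of $p$. The curves are well known \cite{Vollaard,dSG}; what we add is their use as an obstruction to multiplier systems.

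\item
Theorem \ref{thm:cong} confirms Hill's suggestion for all $n$ not dividing $w_2(F)$. We do not determine which of the finitely many divisors of $w_2(F)$ occur. Nor do we prove anything about arithmetic lattices of the second kind, which are built from non-commutative division algebras.
\end{enumerate}

\section{Background on $\SUd$}\label{sec:background}

Give $W=\bC^{d+1}$ the Hermitian form
\[
\langle v,w\rangle=\bar v_1w_{d+1}+\bar v_{d+1}w_1+\sum_{k=2}^d\bar v_kw_k ,
\]
and take $G$ to be its special unitary group. The negative lines in $W$ are parametrized by
\[
\cH=\{\tau=(u,z)\in\bC\times\bC^{d-1}:h(\tau)>0\},\qquad h(\tau)=-2\Re u-|z|^2,
\]
the line $\cL_\tau$ being spanned by $\binom\tau1$. The formula $g\binom\tau1=j(g,\tau)\binom{g\tau}1$ defines the action of $G$ on $\cH$ and the automorphy factor $j$. The lines $\cL_\tau$ form an equivariant line bundle $\cL$, whose invariant sections under a lattice are the forms of weight one. The Chern form of the invariant metric on $\cL$ is $\Omega/2\pi$, where
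\begin{equation}\label{eq:metric}
\Omega=-i\partial\bar\partial\log h=\frac{i\,\theta\wedge\bar\theta}{h^2}+\frac ih\sum_kdz_k\wedge d\bar z_k,
\qquad\theta=du+\sum_k\bar z_k\,dz_k .
\end{equation}
Norms and volumes will refer to the invariant K\"ahler form $\Omega$. The $G$-invariant differential forms on $\cH$ are the polynomials in $\Omega$.

If $\Gamma$ is a torsion-free lattice, then $X=\Gamma\backslash\cH$ is a complete K\"ahler manifold of finite volume with the homotopy type of a finite complex. We identify its cohomology with that of $\Gamma$.

\subsection{Covering groups and multiplier systems}\label{sec:covers}

The stabilizer of a point $\tau$ is isomorphic to $\mathrm U(d)$, and on it $j(\cdot,\tau)$ is the inverse of the determinant. So $g\mapsto j(g,\tau)$ induces an isomorphism $\pi_1(G)\to\pi_1(\bC^\times)$. It follows that $\tilde G^{(n)}$ is the group of pairs $(g,\ell)$, where $\ell$ is a holomorphic $n$-th root of $j(g,\cdot)$, with product
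\[
(g,\ell)(g',\ell')=(gg',(\ell\circ g')\cdot\ell').
\]
Replacing roots by logarithms gives $\tilde G$. For a torsion-free lattice $\Gamma$, the preimage $\tilde\Gamma\subset\tilde G$ is thus the fundamental group of the complement of the zero section in the bundle $\cL$ over $X$. For one of the two generators $c$ of $\ker(\tilde G\to G)$, which we fix, we therefore have
\[
\sigma=c_1(\cL)\in H^2(X,\Z)
\]
(see \cite[\S2.1]{ST2}). In de Rham cohomology $\sigma$ is represented by $\Omega/2\pi$.

Following \cite{Hill1}, a \emph{multiplier system of weight $\frac an$} on a lattice $\Gamma$ is a function $\ell:\Gamma\times\cH\to\bC^\times$, holomorphic in the second variable, such that
\[
\ell(gg',\tau)=\ell(g,g'\tau)\,\ell(g',\tau),\qquad\ell(g,\tau)^n=\chi(g)\,j(g,\tau)^a
\]
for some character $\chi:\Gamma\to\bC^\times$. A lift of $\Gamma$ to $\tilde G^{(n)}$ is the same thing as a multiplier system of weight $\frac1n$ with $\chi=1$. Hence Theorem \ref{thm:mult} follows from Theorem \ref{thm:main}. In general, $\ell$ defines a $\Gamma$-equivariant line bundle $\cM$ on $\cH$ with
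\begin{equation}\label{eq:root}
\cM^n\cong\cL^a\otimes\chi .
\end{equation}

\subsection{The family of abelian varieties}\label{sec:abelian}

Choose embeddings $\iota_1,\iota_2,\ldots$ of $E$ in $\bC$, one above each real place of $F$, and put $V_\iota=V\otimes_{E,\iota}\bC$. We number them so that $V_{\iota_1}=W$. After scaling the Hermitian form by an element of $F$, we may assume that $V_{\iota_k}$ is positive definite for $k\ge2$. Choose $\delta\in E$ with $\bar\delta=-\delta$ and $i\,\iota_k(\delta)>0$ for all $k$. Then
\[
\omega(x,y)=\Tr_{E/\Q}\big(\delta\langle x,y\rangle\big)
\]
is a symplectic form on $V$ over $\Q$.

For $\tau\in\cH$, let $I_\tau$ be the complex structure on $V\otimes_\Q\R=\bigoplus_kV_{\iota_k}$ which is $-i$ on $\cL_\tau$ and $i$ on its orthogonal complement. It preserves $\omega$, and $\omega(x,I_\tau x)>0$ for $x\ne0$. So a $\Z$-lattice $\Lambda\subset V$ on which $\omega$ is integral gives polarized abelian varieties
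\[
A_\tau=(V\otimes_\Q\R,I_\tau)/\Lambda
\]
of dimension $s=(d+1)[F:\Q]$.

The Lie algebra of $A_\tau$ is the quotient of $V\otimes_\Q\bC=\bigoplus_k(V_{\iota_k}\oplus V_{\bar\iota_k})$ by the $(-i)$-eigenspace of $I_\tau$. This eigenspace is the sum of $\cL_\tau$, the annihilator of $\cL_\tau$ in $V_{\bar\iota_1}\cong W^\vee$, and the spaces $V_{\bar\iota_k}$ with $k\ge2$. It varies holomorphically with $\tau$, and we obtain an isomorphism of $\SU(V)$-equivariant holomorphic bundles
\begin{equation}\label{eq:lie}
\Lie A\cong(W/\cL)\oplus\cL^{-1}\oplus\bigoplus_{k\ge2}V_{\iota_k}.
\end{equation}
The field $E$ acts on the summands through $\iota_1$, $\bar\iota_1$ and $\iota_k$ respectively.

Let $\cE=(\Lie A)^\vee$ be the Hodge bundle. The group $\SU(V)$ acts trivially on each $\det V_{\iota_k}$, and the holomorphic cotangent bundle of $\cH$ is $T^*\cH=(W/\cL)^\vee\otimes\cL$. Therefore, equivariantly,
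\begin{equation}\label{eq:hodge}
\det\cE\cong\cL^2,\qquad T^*\cH\text{ is a direct summand of }\cE\otimes\cL .
\end{equation}

\section{Example: a non-arithmetic lattice in $\SU(2,1)$}\label{sec:example}

Let $\overline M_{0,5}$ be the moduli space of stable rational curves with five marked points. Its boundary consists of ten smooth rational curves $D_{ik}$, along which the points $i$ and $k$ come together. For the weights $(\mu_1,\ldots,\mu_5)=\frac1{12}(4,4,4,5,7)$, the numbers $m_{ik}=(1-\mu_i-\mu_k)^{-1}$ are
\[
m_{12}=m_{13}=m_{23}=3,\qquad m_{i4}=4,\quad m_{i5}=12\quad(i\le3),\qquad m_{45}=\infty .
\]
The space of stable configurations for these weights is $Q=\overline M_{0,5}\setminus D_{45}$. By the main theorem of Deligne and Mostow \cite{DM}, $Q$ is the quotient of $\cH$ by a lattice in $\PU(2,1)$, and the quotient map $\pi:\cH\to Q$ is ramified with index $m_{ik}$ along $D_{ik}$. Let $\Gamma\subset\SU(2,1)$ be the preimage of this lattice. The fractional parts of the numbers $5\mu_i$ add up to $3$. As this is neither $1$ nor $4$, the criterion of \cite[\S12]{DM} shows that $\Gamma$ is not arithmetic.

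\begin{lemma}\label{lem:example}
The group $\Gamma$ has a torsion-free subgroup $\Gamma'$ of finite index on which \eqref{eq:cup} holds with $r=4$.
\end{lemma}

\begin{proof}
Let $f_i:\overline M_{0,5}\to\overline M_{0,4}=\bP^1$ be the map which forgets the $i$-th point, and let $C_i$ be the class of a fibre. The fibres over the three boundary points of $\overline M_{0,4}$ are the divisors $D_{ab}+D_{a'b'}$, where $\{a,b,a',b'\}$ is the complement of $i$. We have $C_i^2=0$ and $C_i\cdot C_k=1$ for $i\ne k$. This matrix is non-singular, so the $C_i$ form a basis of the five-dimensional space $H^2(\overline M_{0,5},\Q)$. Since $C_i\cdot D_{45}$ is $0$ for $i\le3$ and $1$ for $i=4,5$, we find
\[
2D_{45}=C_1+C_2+C_3-C_4-C_5 .
\]
As $H^1(D_{45},\Q)=0$, the Gysin sequence shows that $H^2(\overline M_{0,5},\Q)\to H^2(Q,\Q)$ is surjective. Hence $H^2(Q,\Q)$ is spanned by $C_1,\ldots,C_4$. The group $\Gamma$ acts properly on the contractible space $\cH$, so $H^2(\Gamma,\Q)=H^2(Q,\Q)$. It is therefore enough to show that each of $C_1,\ldots,C_4$ becomes a single cup product on a subgroup of finite index.

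Consider $f_1\circ\pi:\cH\to\bP^1$. The three special fibres of $f_1$ are
\[
D_{23}+D_{45},\qquad D_{24}+D_{35},\qquad D_{25}+D_{34}.
\]
Their pullbacks to $\cH$ are divisible, as divisors, by $3$, $4$ and $4$; for the first of them, recall that $D_{45}$ does not meet $Q$. The same holds for $f_2$ and $f_3$ by symmetry. The special fibres of $f_4$ are $D_{12}+D_{35}$, $D_{13}+D_{25}$ and $D_{23}+D_{15}$, and each pulls back to a divisor divisible by $3$.

For $i\le3$ let $T_i$ be the orientation-preserving $(3,4,4)$ triangle group, acting on the disc $Y_i$. Let $T_4$ be the $(3,3,3)$ triangle group, acting on $Y_4=\bC$. The divisibilities above say that $f_i\circ\pi$ lifts locally through $Y_i\to T_i\backslash Y_i=\bP^1$. As $f_i\circ\pi$ is not constant, $T_i$ permutes the germs of lifts at any point simply transitively. Since $\cH$ is simply connected, there is a global lift $\cH\to Y_i$, and it is equivariant for a homomorphism $\Gamma\to T_i$.

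Choose torsion-free subgroups $T_i'\subset T_i$ of finite index, and a torsion-free subgroup $\Gamma'\subset\Gamma$ of finite index which maps into each $T_i'$. Then $\Gamma'\backslash\cH\to\bP^1$ factors through $T_i'\backslash Y_i$, a compact Riemann surface of positive genus. Every rational class of degree two on such a surface is a cup product of two classes of degree one. The same is therefore true of the pullback of $C_i$ to $\Gamma'\backslash\cH$.
\end{proof}

\section{Proof of Theorems \ref{thm:main}, \ref{thm:linear} and \ref{thm:nonarith}}\label{sec:main}

We take Lemma \ref{key} for granted in this section. The passage from cup products to lifts is due to Stover and Toledo \cite{ST1} and to Hill \cite{Hill1}. We include it to make clear that neither compactness nor arithmeticity plays a role.

Let $\mathbf H$ be the Heisenberg group $\Z^r\times\Z^r\times\Z$, with product
\[
(x,y,t)(x',y',t')=(x+x',\,y+y',\,t+t'+x\cdot y').
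\]
It is a group of unipotent matrices in $\GL_{r+2}(\Z)$.

\begin{proposition}\label{prop:lift}
Let $\Gamma'\subset G$ be a torsion-free lattice satisfying \eqref{eq:cup}. Then its preimage $\tilde\Gamma'\subset\tilde G$ embeds in $\Gamma'\times\mathbf H$. For each $n\ge1$, a subgroup of index $O(n^r)$ in $\Gamma'$ lifts to $\tilde G^{(n)}$.
\end{proposition}

\begin{proof}
We have $H^k(\Gamma',\Q)=H^k(\Gamma',\Z)\otimes\Q$. After rescaling, we may therefore assume that the $\phi_i$ and $\psi_i$ are homomorphisms to $\Z$ and that
\[
N\sigma=\sum_{i=1}^r\phi_i\cup\psi_i\qquad\text{in }H^2(\Gamma',\Z)
\]
for an integer $N\ge1$. The left side classifies the pushout of $\tilde\Gamma'$ along multiplication by $N$ on $\Z$. The right side classifies the pullback of the extension $\mathbf H\to\Z^{2r}$ along $(\phi,\psi):\Gamma'\to\Z^{2r}$. Hence there is a homomorphism $\rho:\tilde\Gamma'\to\mathbf H$ with $\rho(c)=(0,0,N)$. It is injective on $\langle c\rangle$, so together with the projection to $\Gamma'$ it gives the required embedding.

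The elements of $\mathbf H$ with $x\equiv0$ and $t\equiv0\bmod Nn$ form a subgroup of index $(Nn)^{r+1}$. Let $\Delta_n$ be its preimage under $\rho$, and let $\Gamma_n$ be the image of $\Delta_n$ in $\Gamma'$. We have $\Delta_n\cap\langle c\rangle=\langle c^n\rangle$. So the subgroup $\Delta_n/\langle c^n\rangle$ of $\tilde G^{(n)}$ maps isomorphically onto $\Gamma_n$, and
\[
[\Gamma':\Gamma_n]=\tfrac1n[\tilde\Gamma':\Delta_n]\le N^{r+1}n^r .\qedhere
\]
\end{proof}

\begin{proof}[Proof of the three theorems]
Theorem \ref{thm:main} follows from Lemma \ref{key} and Proposition \ref{prop:lift}. For Theorem \ref{thm:linear}, shrink $\Gamma'$ so that it lies in $\SU(V)$ and preserves a lattice in $V$. Then $\Gamma'\times\mathbf H$ is linear over $\Z$. The preimage of $\Gamma$ in $\tilde G$ contains $\tilde\Gamma'$ with finite index, and the preimage in $\tilde G^{(n)}$ contains a copy of $\Gamma_n$ with finite index. Inducing faithful representations from these subgroups proves the theorem.

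Theorem \ref{thm:nonarith} follows in the same way from Lemma \ref{lem:example}, with representations over $\bC$. Residual finiteness then holds by Malcev's theorem on finitely generated linear groups.
\end{proof}

\section{Proof of Lemma \ref{key}}\label{sec:key}

We construct a holomorphic $1$-form, check that it is square-integrable, and then average over Hecke operators. The first two steps are known results, for which we give short proofs.

\subsection{A holomorphic $1$-form}

The use of theta series to produce cohomology in degree one goes back to Kazhdan \cite{Kazhdan} and Shimura \cite{Shimura}.

\begin{lemma}\label{lem:theta}
If $\Gamma$ is arithmetic of the first kind, then some subgroup of finite index in $\Gamma$ fixes a non-zero holomorphic $1$-form on $\cH$.
\end{lemma}

\begin{proof}
In Section \ref{sec:abelian}, take $\Lambda$ to be the span of a symplectic basis of $(V,\omega)$. The basis gives a homomorphism $\SU(V)\to\Sp_{2s}(\Q)$ and an equivariant holomorphic period map $\tau\mapsto Z(\tau)$ to the Siegel upper half space of degree $s$. It also trivializes $\cE$, in such a way that an element with image $\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)$ has automorphy factor $CZ(\tau)+D$.

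For $b\in\Q^s$ consider the vector-valued series
\[
\Theta_b(Z)=\sum_{m\in\Z^s}m\,\exp\big(\pi i\,m^tZm+2\pi i\,m^tb\big).
\]
Up to a constant, it is the gradient at the origin of the theta function with characteristic $(0,b)$. Differentiating the classical transformation law of that function \cite[Chapters II and V]{Igusa} gives
\begin{equation}\label{eq:theta}
\Theta_b(\gamma Z)=\varepsilon(\gamma)\det(CZ+D)^{1/2}\,(CZ+D)\,\Theta_b(Z),\qquad\varepsilon(\gamma)^8=1,
\end{equation}
for all $\gamma$ in a congruence subgroup of $\Sp_{2s}(\Z)$ depending on $b$. Some subgroup $\Gamma_b\subset\Gamma\cap\SU(V)$ of finite index in $\Gamma$ maps into this congruence subgroup.

Since $\det\cE\cong\cL^2$ and $\cH$ is simply connected, there is a nowhere vanishing holomorphic function $\kappa$ on $\cH$ with
\[
\det(CZ(\tau)+D)=\left(j(\gamma,\tau)\,\frac{\kappa(\gamma\tau)}{\kappa(\tau)}\right)^2\qquad(\gamma\in\SU(V)).
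\]
By \eqref{eq:theta}, the function $\Theta_b(Z(\tau))/\kappa(\tau)$ is then a section of $\cE\otimes\cL$ which each element of $\Gamma_b$ multiplies by an eighth root of unity. Its projection $\eta_b$ to the summand $T^*\cH$ in \eqref{eq:hodge} has the same property. If $\eta_b\ne0$, then these roots of unity form a character of $\Gamma_b$, whose kernel has finite index and fixes $\eta_b$.

To find $b$ with $\eta_b\ne0$, it suffices to show that for fixed $Z$ the vectors $\Theta_b(Z)$ span $\bC^s$. Suppose that a linear form $\lambda$ kills all of them. By continuity, the Fourier series
\[
\sum_m\lambda(m)\exp(\pi i\,m^tZm)\exp(2\pi i\,m^tb)
\]
vanishes for all $b\in\R^s$. So $\lambda(m)=0$ for all $m\in\Z^s$, and $\lambda=0$.
\end{proof}

\subsection{Behaviour at the cusps}

A much more general square-integrability theorem has been proved by Ma \cite{Ma}. The case that we need is elementary.

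\begin{lemma}\label{lem:L2}
Let $\Gamma\subset G$ be a torsion-free arithmetic lattice. Every holomorphic $1$-form $\eta$ on $X=\Gamma\backslash\cH$ is square-integrable and closed.
\end{lemma}

\begin{proof}
By reduction theory, $X$ is covered by a compact set and the images of finitely many Siegel sets. Consider one of these. After conjugating $\Gamma$, we may assume that it has the form
\[
\{h\ge h_0,\ |z|\le C,\ |\Im u|\le C\},\qquad h_0>0,
\]
and that $\Gamma\cap\mathbf N$ is a cocompact lattice in the unipotent group $\mathbf N$ of maps
\[
(u,z)\mapsto\big(u-\bar b^tz-\tfrac12|b|^2+it,\ z+b\big),\qquad b\in\bC^{d-1},\ t\in\R .
\]
The group $\mathbf N$ fixes $h$, $\theta$ and the forms $dz_k$, and it is transitive on the horosphere $h=1$.

The lattice $\Gamma\cap\mathbf N$ contains a translation $u\mapsto u+iT$ with $T>0$. Putting $q=e^{2\pi u/T}$, we may expand
\[
\eta=f\,du+\sum_kg_k\,dz_k=\sum_{m\in\Z}q^m\Big(f_m(z)\,du+\sum_kg_{k,m}(z)\,dz_k\Big),
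\]
where the $f_m$ and $g_{k,m}$ are entire. The translations in $\Im u$ are central in $\mathbf N$, so each term of the sum over $m$ is invariant under $\Gamma\cap\mathbf N$. Its coefficients with respect to the invariant frame $\theta,dz_k$ are
\[
q^mf_m\qquad\text{and}\qquad q^m(g_{k,m}-\bar z_kf_m).
\]
These functions are therefore bounded on the horosphere $h=1$, where $|q|=e^{-\pi(1+|z|^2)/T}$.

If $m<0$, it follows that $f_m(z)\to0$ as $|z|\to\infty$. So $f_m=0$, and then $g_{k,m}=0$ for the same reason. If $m=0$, it follows that $f_0$ is constant and that $g_{k,0}-\bar z_kf_0$ is bounded. The mean value of $e^{it}(g_{1,0}-\bar z_1f_0)$ over the circle $z=(Re^{it},0,\ldots,0)$ is $-Rf_0$. Letting $R\to\infty$ gives $f_0=0$.

Thus $f$ and the $g_k$ extend holomorphically in $(q,z)$ across $q=0$, and $f$ vanishes there. On the Siegel set we get $f=O(e^{-\pi h/T})$ and $g_k=O(1)$. By \eqref{eq:metric}, $|\eta|^2$ is a constant multiple of
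\[
h^2|f|^2+h\sum_k|g_k-\bar z_kf|^2=O(h),
\]
and the volume form is a constant multiple of $h^{-d-1}$ times Lebesgue measure in $(h,\Im u,z)$. Since $d\ge2$, the integral $\int_{h_0}^\infty h^{-d}\,dh$ converges, and $\eta$ is square-integrable.

Finally, a holomorphic form on a K\"ahler manifold is harmonic, and a square-integrable harmonic form on a complete Riemannian manifold is closed \cite{AV}.
\end{proof}

\subsection{Averaging over Hecke operators}

Let $\Gamma\subset\SU(V)$ be a torsion-free arithmetic lattice and put $X=\Gamma\backslash\cH$. For $g\in\SU(V)$, write $\Gamma g\Gamma$ as a disjoint union of cosets $\Gamma g_1,\ldots,\Gamma g_e$, with $g_1=g$ and $g_i\in g\Gamma$. The Hecke operator
\[
T_g\beta=\frac1e\sum_{i=1}^eg_i^*\beta
\]
acts on the $\Gamma$-invariant forms on $\cH$.

\begin{proposition}\label{prop:average}
Let $\alpha$ be a smooth closed real $2$-form on $X$. Suppose that $|\alpha|$ is integrable and that $\int_X\alpha\wedge\Omega^{d-1}\ne0$. Then the class of $\Omega$ in $H^2(X,\R)$ is a finite linear combination of the classes of the forms $T_g\alpha$ with $g\in\SU(V)$.
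\end{proposition}

We cannot assume that $\alpha$ is square-integrable, since in the application it is a product of two square-integrable forms. For this reason we average a bounded test form in place of $\alpha$. The use of a vector of least norm is borrowed from the standard proof of the mean ergodic theorem.

\begin{proof}
Let $\beta$ and $\xi$ be measurable real forms on $\cH$ of degrees $2$ and $2d-2$, both invariant under a subgroup $\Delta\subset\Gamma$ of finite index. If $\beta$ is integrable modulo $\Delta$ and $\xi$ is bounded, put
\[
B(\beta,\xi)=\frac1{\vol(\Delta\backslash\cH)}\int_{\Delta\backslash\cH}\beta\wedge\xi,
\qquad
\|\xi\|^2=\frac1{\vol(\Delta\backslash\cH)}\int_{\Delta\backslash\cH}|\xi|^2 .
\]
Neither quantity depends on $\Delta$. Each $g\in\SU(V)$ commensurates $\Gamma$ and acts on $\cH$ by a holomorphic isometry, so
\begin{equation}\label{eq:invariance}
B(g^*\beta,g^*\xi)=B(\beta,\xi),\qquad\|g^*\xi\|=\|\xi\| .
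\end{equation}
In particular $B(T_g\alpha,\xi)=B(g^*\alpha,\xi)$ whenever $\xi$ is $\Gamma$-invariant.

Suppose that the proposition is false. The space $H^2(X,\R)$ is finite-dimensional, and its dual is $H^{2d-2}_c(X,\R)$ by Poincar\'e duality. So there is a smooth compactly supported form $\xi=\xi_1$ on $X$ satisfying
\begin{equation}\label{eq:conditions}
B(\Omega,\xi)=1,\qquad B(g^*\alpha,\xi)=0\quad\text{for all }g\in\SU(V).
\end{equation}
Let $\cK$ be the set of measurable real $(2d-2)$-forms $\xi$ on $X$ which satisfy \eqref{eq:conditions} and the bound $|\xi|\le\sup|\xi_1|$ almost everywhere. This is a non-empty convex subset of the Hilbert space of square-integrable forms. It is also closed. Indeed, a convergent sequence in $\cK$ has a subsequence which converges almost everywhere. The limit obeys the same bound, and it satisfies \eqref{eq:conditions} by dominated convergence, because $\Omega$ and $g^*\alpha$ are integrable. Hence $\cK$ has a unique element $\xi_0$ of least norm.

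Fix $g\in\SU(V)$. By \eqref{eq:invariance}, each $g_i^*\xi_0$ satisfies \eqref{eq:conditions} and the pointwise bound. Their mean $T_g\xi_0$ is $\Gamma$-invariant, so it lies in $\cK$. Therefore
\[
\|\xi_0\|\le\|T_g\xi_0\|\le\frac1e\sum_i\|g_i^*\xi_0\|=\|\xi_0\| .
\]
Equality in the first step gives $T_g\xi_0=\xi_0$. Equality in the second step, for vectors of equal length in a Hilbert space, forces the $g_i^*\xi_0$ to coincide. Thus $g^*\xi_0=\xi_0$.

The group $\SU(V)$ is dense in $G$, and $G$ acts continuously on locally square-integrable forms. So $\xi_0$ is $G$-invariant, and hence equals $\lambda\Omega^{d-1}$ almost everywhere for some $\lambda\in\R$. The first equation in \eqref{eq:conditions} shows that $\lambda\ne0$. The second, with $g=1$, then gives $\int_X\alpha\wedge\Omega^{d-1}=0$, contrary to the hypothesis.
\end{proof}

\begin{proof}[Proof of Lemma \ref{key}]
By Lemma \ref{lem:theta}, we may shrink $\Gamma$ so that it is torsion-free, lies in $\SU(V)$, and fixes a holomorphic $1$-form $\eta\ne0$. By Lemma \ref{lem:L2}, the form
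\[
\alpha=\Re\eta\wedge\Im\eta=\tfrac i2\,\eta\wedge\bar\eta
\]
is closed and integrable. Moreover $\alpha\wedge\Omega^{d-1}$ is a positive constant multiple of $|\eta|^2\Omega^d$, so its integral is not zero. Proposition \ref{prop:average} provides real numbers $a_i$, finitely many elements $g_i\in\SU(V)$ and a $\Gamma$-invariant $1$-form $\beta$ such that
\[
\Omega=\sum_ia_i\,(g_i^*\Re\eta)\wedge(g_i^*\Im\eta)+d\beta .
\]
The forms $g_i^*\Re\eta$ and $g_i^*\Im\eta$ are closed, and they are invariant under $\Gamma'=\Gamma\cap\bigcap_ig_i^{-1}\Gamma g_i$. So $\sigma$ lies in the image of the cup product
\[
H^1(\Gamma',\R)\otimes H^1(\Gamma',\R)\to H^2(\Gamma',\R).
\]
This linear map and the class $\sigma$ are both defined over $\Q$, and \eqref{eq:cup} follows.
\end{proof}

\section{Weights on congruence subgroups}\label{sec:cong}

We now prove Theorem \ref{thm:cong}. Let $\Gamma\subset\SU(V)$ be a congruence subgroup with a multiplier system of weight $\frac an$, so that we have an equivariant line bundle $\cM$ as in \eqref{eq:root}.

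Choose an orthogonal basis of $V$, numbered so that $v_1$ and $v_2$ are positive at $\iota_1$ and $v_3$ is negative. The span $V'$ of these three vectors determines a two-dimensional ball in $\cH$, and $\cL$ restricts to the corresponding bundle on this ball. The group $\Gamma\cap\SU(V')$ is a congruence subgroup, and \eqref{eq:root} survives restriction. We may therefore assume that $d=2$.

\subsection{An integral model}

Put $\Lambda=\cO_Ev_1\oplus\cO_Ev_2\oplus\cO_Ev_3$, and multiply $\delta$ by a positive integer so that $\omega$ is integral on $\Lambda$. Let $D$ be the degree of the resulting polarization of $A_\tau$. After shrinking $\Gamma$, we may assume that for some $m\ge3$ it consists of all elements of $\SU(V)$ which preserve $\Lambda$ and act trivially on $\Lambda/m\Lambda$. This group is torsion-free. The same conditions in the full unitary group define the same subgroup, since the determinant of such an element is a root of unity congruent to $1$ modulo $m$.

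Consider abelian schemes $A$ of dimension $3[F:\Q]$ equipped with an action of $\cO_E$, a polarization of degree $D$ whose Rosati involution induces complex conjugation on $\cO_E$, and an $\cO_E$-linear isomorphism $\Lambda/m\Lambda\cong A[m]$. They have a quasi-projective fine moduli scheme $\cS$ over $\Z[1/mD]$. By the previous paragraph, the family $A_\tau$ identifies $X=\Gamma\backslash\cH$ with a connected component of $\cS_\bC$. (For these standard facts, compare \cite[\S\S5, 8]{Kottwitz}.) By \eqref{eq:lie}, $\cL$ is the algebraic line bundle on $X$ dual to the $\bar\iota_1$-eigenspace of the Lie algebra of the universal abelian scheme.

The flat line bundle defined by $\chi$ has torsion Chern class. So \eqref{eq:root} gives an integer $t\ge1$ with $ta\,c_1(\cL)=tn\,c_1(\cM)$ in $H^2(X,\Z)$. The Kummer sequence and Artin's comparison theorem show that the Chern class induces an injection
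\[
\Pic(X)/tn\Pic(X)\hookrightarrow H^2(X,\Z/tn),
\]
where $\Pic(X)$ is the algebraic Picard group; this does not require $X$ to be compact. Hence there is an \emph{algebraic} line bundle $\cN$ on $X$ with
\begin{equation}\label{eq:algroot}
\cN^{tn}\cong\cL^{ta}.
\end{equation}

Let $x\in X$ be the image of the negative line through $v_3$. As a polarized abelian variety with $\cO_E$-action, its fibre is a product $A_1\times A_2\times A_3$, where $A_i$ has lattice $\cO_Ev_i$. Of the two embeddings $\iota_1$ and $\bar\iota_1$, only the first occurs in $\Lie A_1$ and $\Lie A_2$, and only the second occurs in $\Lie A_3$.

All of these objects are of finite presentation, so they descend to a finitely generated subring $R\subset\bC$. Precisely, we choose $R$ so that:
\begin{enumerate}
\item $R$ contains the images of $\cO_E$ under all embeddings, and $2nmD$ and the discriminant of $E$ are units in $R$;
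\item $X$ comes from an open and closed subscheme $\cX\subset\cS_R$;
\item $\cN$ and the isomorphism \eqref{eq:algroot} are defined on $\cX$, where $\cL$ still denotes the dual of the $\bar\iota_1$-eigenspace of the Lie algebra;
\item the point $x$ and the product decomposition of its fibre are defined over $R$.
\end{enumerate}

The morphism $\Spec R\to\Spec\cO_E$ given by $\iota_1$ is dominant and of finite type, so its image omits only finitely many primes. Call a prime $\mathfrak p$ of $F$ \emph{good} if its norm is a prime number $p$, it is inert in $E$, and $\fP=\mathfrak p\cO_E$ lies in this image. For a good prime, fix a homomorphism $R\to k=\overline{\mathbb F}_p$ whose composite with $\iota_1$ has kernel $\fP$. By condition 1, $p$ is unramified in $E$ and prime to $2nmD$. The completion of $\cO_E$ at $\fP$ is $\Z_{p^2}$, and $\iota_1,\bar\iota_1$ are the only embeddings whose reductions $\cO_E\to k$ have kernel $\fP$.

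\subsection{A complete curve in characteristic $p$}

Let $Y$ be the perfection of the Fermat curve
\[
Y_0:\quad x_1^{p+1}+x_2^{p+1}+x_3^{p+1}=0
\]
over $k$. We have $\Pic(Y)=\Pic(Y_0)[1/p]$, so a line bundle on $Y$ has a degree in $\Z[1/p]$.

\begin{proposition}\label{prop:curve}
For every good prime there is a morphism $Y\to\cX_k$ under which $\cL$ pulls back to a bundle of degree $(p^2-1)/p$.
\end{proposition}

The family below is a unitary analogue of Moret-Bailly's pencil \cite{MB}. For $F=\Q$ it traces out a component of the supersingular locus described by Vollaard \cite{Vollaard}, and the automorphic bundles on such components are studied by de Shalit and Goren \cite{dSG}. We give the construction because we need it for every $F$, and inside a prescribed component of $\cS$.

We use the following theorem of Gabber \cite[Theorem D]{Lau}. Let $S$ be a perfect ring of characteristic $p$, with Witt ring $\bW(S)$ and Frobenius $\varphi$. Then $p$-divisible groups over $S$ are equivalent to finite projective $\bW(S)$-modules $M$ with a $\varphi$-linear operator $\sF$ and a $\varphi^{-1}$-linear operator $\sV$ such that $\sF\sV=\sV\sF=p$. We take the covariant equivalence. It is compatible with base change and duality, and the Lie algebra is $M/\sV M$.

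\begin{proof}
\emph{Step 1: the base point.}
Let $A=A_1\times A_2\times A_3$ be the reduction to $k$ of the fibre at $x$, and let $M$ be the Dieudonn\'e module of $A[\fP^\infty]$. The action of $\Z_{p^2}$ gives a grading $M=M_0\oplus M_1$, with $M_0$ corresponding to $\iota_1$ and $M_1$ to $\bar\iota_1$. The operators $\sF$ and $\sV$ map each piece into the other. Since $\bar\fP=\fP$ and $p\nmid D$, the polarization gives a perfect alternating form $[\ ,\ ]$ on $M$. Both pieces are isotropic, and $[\sF v,w]=\varphi([v,\sV w])$.

The module $M$ is the orthogonal sum of the modules $M^{(i)}$ of the groups $A_i[\fP^\infty]$. These groups have height two, so each $M^{(i)}_0$ and $M^{(i)}_1$ has rank one. For $i=1,2$, the description of $\Lie A_i$ gives $\sV M_0^{(i)}=M_1^{(i)}$ and $\sV M_1^{(i)}=pM_0^{(i)}$. For $i=3$ the indices $0$ and $1$ are exchanged. Consequently
\[
\sF M_0^{(i)}=\sV M_0^{(i)}=
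\begin{cases}
M_1^{(i)}&i=1,2,\\
pM_1^{(i)}&i=3.
\end{cases}
\]
So $\sV^{-1}\sF$ is a $\varphi^2$-linear bijection of $M^{(i)}_0$. As $k$ is algebraically closed, $M_0^{(i)}$ has a generator $e_i$ with $\sF e_i=\sV e_i$.

Choose $\epsilon\in\Z_{p^2}^\times$ with $\varphi(\epsilon)=-\epsilon$. On the $\Q_{p^2}$-span of the $e_i$ we have $\sF=\sV$, and
\[
\{v,w\}=\epsilon\,[v,\sF w]
\]
is a Hermitian form. The $e_i$ are orthogonal, and the numbers $\{e_i,e_i\}$ have valuations $0,0,1$. Recall that every unimodular Hermitian $\Z_{p^2}$-lattice has an orthonormal basis, so that there is only one of each rank. We may therefore replace $e_1,e_2$ by another basis of their $\Z_{p^2}$-span, with $\{e_1,e_1\}=\{e_2,e_2\}=0$ and $\{e_1,e_2\}=1$. The form $p\{\ ,\ \}$ is then unimodular on the $\Z_{p^2}$-lattice spanned by
\[
p^{-1}e_1,\qquad e_2,\qquad p^{-1}e_3 .
\]
Let $b_1,b_2,b_3$ be a basis of this lattice which is orthonormal for $p\{\ ,\ \}$.

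Let $P_0$ be the $\bW(k)$-span of the $b_i$, and put $P_1=\sF P_0=\sV P_0$. Then $\sF P_1=\sV P_1=pP_0$, and $p[\ ,\ ]$ is a perfect pairing between $P_0$ and $P_1$. Write $\bar P_i=P_i/pP_i$. By construction, $M_0$ is the preimage in $P_0$ of the line spanned by $e_2$ in $\bar P_0$. Since $M_1$ is dual to $M_0$ under $[\ ,\ ]$, it is the preimage in $P_1$ of the annihilator of that line.

\emph{Step 2: moving the line.}
Use the basis $b_i$ to regard $Y_0$ as a curve in the projective plane of lines in $\bar P_0$. For $v=\sum x_ib_i$ modulo $p$ we have
\begin{equation}\label{eq:fermat}
\epsilon p\,[v,\sF v]=\sum x_i^{p+1},\qquad\epsilon p\,[v,\sV v]=\Big(\sum x_i^{p+1}\Big)^{1/p}.
\end{equation}
In particular, the line spanned by $e_2$ is a point $y_0\in Y(k)$.

Let $U\subset\bar P_0\otimes\cO_Y$ be the tautological line bundle, and let $U^\perp\subset\bar P_1\otimes\cO_Y$ be its annihilator. Over an affine open subset $\Spec S$ of $Y$, define
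\[
M_0'\subset P_0\otimes\bW(S),\qquad M_1'\subset P_1\otimes\bW(S)
\]
to be the preimages of $U$ and $U^\perp$. If the open set is small enough, $P_0\otimes\bW(S)$ has a basis $u_1,u_2,u_3$ such that $u_1$ lifts a generator of $U$. Let $u_1^*,u_2^*,u_3^*$ be the dual basis for $p[\ ,\ ]$. Then $M_0'$ has the basis $u_1,pu_2,pu_3$ and $M_1'$ has the basis $pu_1^*,u_2^*,u_3^*$. So $M'=M_0'\oplus M_1'$ is free, and it is self-dual for $[\ ,\ ]$.

The operators $\sF$ and $\sV$ send $M_1'$ into $pP_0\otimes\bW(S)\subset M_0'$. They send $M_0'$ into $M_1'$ by \eqref{eq:fermat}. Thus the modules $M'$ are Dieudonn\'e modules, and they define a $p$-divisible group $\mathcal G$ over $Y$.

\emph{Step 3: the abelian scheme.}
Both $M'$ and $M\otimes\bW(S)$ lie between $(P_0\oplus P_1)\otimes\bW(S)$ and $p$ times this module. So multiplication by $p$ maps each into the other, and defines an isogeny $A[\fP^\infty]_Y\to\mathcal G$. Let $K\subset A_Y$ be the product of its kernel with the groups $A[\mathfrak Q]_Y$, where $\mathfrak Q$ runs over the other primes of $E$ above $p$. Put $A'=A_Y/K$.

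The quotient map divided by $p$ is a quasi-isogeny $A_Y\to A'$. It is an isomorphism on the torsion away from $\fP$, and at $\fP$ it identifies the Dieudonn\'e module of $A'$ with $M'$. Use it to transport the $\cO_E$-action, the polarization and the level structure to $A'$. Since $M'$ is graded and self-dual, we obtain an integral action of $\cO_E$ and a polarization of degree $D$. This defines a morphism $Y\to\cS_k$. At $y_0$ we have $M'=M$, so $y_0$ maps to the reduction of $x$. As $Y$ is connected, the morphism factors through $\cX_k$.

\emph{Step 4: the degree.}
The pullback of $\cL^{-1}$ is the $\bar\iota_1$-part of $\Lie A'$, namely
\[
M_1'/\sV M_0'=U^\perp/\sV U .
\]
The curve $Y_0$ has degree $p+1$, so $\deg U=-(p+1)$. The exact sequence
\[
0\to U^\perp\to\bar P_1\otimes\cO_Y\to U^{-1}\to0
\]
gives $\deg U^\perp=-(p+1)$. The Frobenius pullback of $\sV U$ is isomorphic to $U$, so $\deg\sV U=-(p+1)/p$. Hence $\cL$ has degree $(p+1)-(p+1)/p=(p^2-1)/p$ on $Y$.
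\end{proof}

\subsection{Proof of Theorem \ref{thm:cong}}

Let $\mathfrak p$ be a good prime, of norm $p$. Pulling \eqref{eq:algroot} back to $Y$ and taking degrees, we get
\[
a\,\frac{p^2-1}p=n\deg(\cN|_Y)\in n\,\Z[1/p].
\]
Since $n$ is prime to both $a$ and $p$, this means that
\begin{equation}\label{eq:psquared}
p^2\equiv1\pmod n .
\end{equation}

The extension $E(\mu_n)/F$ is abelian. Let $g$ be an element of its Galois group which is non-trivial on $E$. By Chebotarev's theorem, $g$ is the Frobenius element of infinitely many primes of $F$ of prime norm. These primes are inert in $E$, so all but finitely many of them are good. The Frobenius element of a prime of norm $p$ acts on $\mu_n$ as the $p$-th power. By \eqref{eq:psquared}, $g^2$ acts trivially on $\mu_n$.

The elements $g$ just considered form the complement of a subgroup of index two, so they generate $\Gal(E(\mu_n)/F)$. Hence the abelian group $\Gal(F(\mu_n)/F)$ is killed by $2$, and $n$ divides $w_2(F)$. Our reduction to $d=2$ did not change $F$. If the original group has cusps, then $F=\Q$ and $n$ divides $24$. \qed

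\end{document}
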